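# Tropical linear systems with routing, and a polynomial-time algorithm for ARRIVAL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tropical linear equations describe synchronization in discrete event systems, but they cannot describe routing. We show that tropical systems coupled with arbitrary deterministic routers can be solved exactly in polynomial time, provided that feedback does not amplify the flow. In particular, ARRIVAL is in P. This answers a question of Dohrau, Gärtner, Kohler, Matoušek and Welzl; the previous bound was $2^{O(\sqrt n\log n)}$. It also follows that the state of a rotor walk after $T$ steps, on any directed graph, is computable in time polynomial in the size of the graph and $\log T$. A short independent section proves the sharp bound $2r-1$ for the Gondran–Minoux rank of a matrix of tropical rank $r$.

## 1. Introduction

### 1.1 Previous results

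Akian, Gaubert and Guterman [1] studied the solvability of two-sided tropical linear systems and the resulting notions of rank. They later showed that solving such systems is equivalent to solving mean-payoff games [2]. These problems are now known to be in P, by the following theorem of OpenAI [17]. A proof also appears in [16, §3.3].

**Theorem A.** *Let $f:[-1,1]^n\to[-1,1]^n$ be nonexpansive in the maximum norm and given by a dyadic evaluation oracle. A dyadic point $u$ with $\|f(u)-u\|_\infty\le 2^{-s}$ can be computed in time polynomial in $n$ and $s$.*

A principal source of tropical linear systems is the theory of discrete event systems [4], where the unknowns count events. If tokens are also *routed*, for example alternately to the left and to the right, the equations acquire sums and terms such as $\lceil x/2\rceil$ and $\lfloor x/2\rfloor$. The resulting map is in general not nonexpansive in any weighted maximum norm. The classical remedy is the fluid approximation, which replaces both terms by $x/2$ (see [8]). This loses the exact answer.

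The exact problem has been open even when there is routing and nothing else.

**ARRIVAL.** Each vertex of a directed graph has two outgoing edges. A train starts at a vertex $o$. On successive visits to a vertex it uses the two edges alternately, starting with a prescribed one. Does it ever reach a given vertex $d$?

The run can be exponentially long. Dohrau et al. [9] placed the problem in NP ∩ coNP and asked whether it is in P. The main later results are these.

- ARRIVAL is in UP ∩ coUP [12].
- The best general algorithm I know of, by Gärtner, Haslebacher and Hoang [13], takes time $2^{O(\sqrt n\log n)}$.
- Polynomial algorithms are known for bounded feedback vertex sets [13] and for tree-like multigraphs [3]. A quasipolynomial algorithm is known for bounded treewidth [15].
- ARRIVAL reduces to finding a fixed point of an $\ell_1$-contraction [15]. The known running times for that problem are exponential in the dimension [6].

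### 1.2 Routed systems

Fix integers $n\ge1$ and $N\ge2$. Let $E$ be a finite set partitioned into nonempty sets $E_1,\dots,E_n$.

A **router** at $i$ is a family of nondecreasing functions $\varphi_e:\{0,\dots,N\}\to\mathbb Z_{\ge0}$, for $e\in E_i$, such that
$$\sum_{e\in E_i}\varphi_e(k)=k .$$
Thus $\varphi_e(k)$ counts how many of the first $k$ tokens are sent to output $e$. Routers need not be periodic, and we access them only by evaluation. Write $\varphi(x)\in\mathbb R^E$ for the vector with entries $\varphi_e(x_i)$, where $e\in E_i$.

A **form** is a function $y\mapsto c+a\cdot y$ with constant $c\in\mathbb Z$ and **slope** $a\in\mathbb Z_{\ge0}^E$. For each $i$, let $F_i$ be an expression built from forms using min and max. All numbers are written in binary. Put $\langle t\rangle=\min(N,\max(0,t))$, applied coordinatewise to vectors. A **routed system** is the equation
$$x=\langle F(\varphi(x))\rangle,\qquad x\in\{0,\dots,N\}^n. \tag{1}$$
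Its right side is monotone, so it has a least solution $x^*$.

A **selection** is an $n\times E$ matrix $A$ whose $i$th row is a slope occurring in $F_i$. A **switch setting** is an $E\times n$ matrix $P$ whose $i$th column is the unit vector of some $e\in E_i$. The system is **non-amplifying** if the spectral radius satisfies
$$\rho(AP)\le1\quad\text{for every selection }A\text{ and every switch setting }P .$$

There are two basic examples.

- Every selection has column sums at most one. This covers networks in which tokens are never duplicated, such as ARRIVAL.
- Every selection has row sums at most one. This covers two-sided tropical linear systems, where all routers are trivial ($|E_i|=1$).

Corollary 3 gives a class that mixes the two.

### 1.3 New results

**Theorem 1.** *The least solution of a non-amplifying routed system can be computed deterministically in time polynomial in $n$, $|E|$, $\log N$ and the length of $F$, with polynomially many router evaluations. The algorithm needs the following subroutines.*

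*(a) If each $F_i$ is a single form with nonnegative constant, it solves $O(n^3\log N)$ linear systems of order $n$.*

*(b) If each $F_i$ is a minimum of forms with nonnegative constants, it uses linear programming.*

*(c) In general, it uses linear programming and Theorem A.*

Only case (c) depends on Theorem A. The two corollaries below do not.

**Corollary 2.**

*(i) ARRIVAL is in P. An instance with $n$ vertices is decided by solving $O(n^4)$ linear systems of order at most $n$, with entries of polynomial length.*

*(ii) Consider a directed graph with sinks and with periodic routers given in run-length encoding. Suppose that every edge occurs in its router's period and that every vertex can reach a sink. Given initial token numbers in binary, one can compute in polynomial time how often each edge is used before all tokens are absorbed.*

*(iii) For one token on a directed graph with an arbitrary router at every vertex, the position and all edge counts after $T$ steps are computable in time polynomial in the size of the graph and $\log T$.*

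In a *routed Petri net*, each place assigns its successive tokens to its output transitions by a router. A transition can fire when every input place holds a token assigned to it. All arcs have weight one. A *TP-handle* of an elementary circuit is a path from a transition of the circuit to a place of the circuit that shares no arc and no interior node with it.

State machines and event graphs have no TP-handles. By a theorem of Esparza and Silva [11], neither do live and bounded free-choice nets.

**Corollary 3.** *Consider a routed Petri net without TP-handles. Let the initial marking and a bound $N_t$ on the number of firings of each transition $t$ be given in binary. The firing counts and final marking of a maximal firing sequence within these bounds can be computed in polynomial time.*

The non-amplification hypothesis cannot be dropped from Theorem 1 unless P = NP. Computing the least solution of $r=c+\sum_i c_i\lceil r/p_i\rceil$ is NP-hard [10], and this equation becomes a routed system once each term has its own copy of $r$.

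The second theorem concerns the ranks compared in [1]. There it is shown that the tropical rank $r$ is at most the determinantal rank, which is at most the row and column Gondran–Minoux ranks. In the other direction, Guterman and Shitov [14] bounded the Gondran–Minoux ranks by $r^2$ and the determinantal rank by $3r-2$.

**Theorem 4.** *If a max-plus matrix has tropical rank $r\ge1$, then its row and column Gondran–Minoux ranks are at most $2r-1$. The bound is attained for every $r$.*

### 1.4 The idea behind Theorem 1

We keep each router exact at $O(n)$ chosen inputs and make it fluid between them. The resulting system is easy to solve. Its solution may be far from the true one in most coordinates. However, in *at least one* coordinate the two solutions lie between the same two chosen inputs.

We do not know which coordinate this is, so we increase the weight of the relevant interval in every coordinate. The next inputs are chosen as quantiles of the weights. A correct guess then gains more than all the wrong guesses lose. This reweighting is modeled on Clarkson's algorithm for linear programming [7].

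## 2. Preliminaries

Extend each $\varphi_e$ to $[0,N]$ by linear interpolation between consecutive integers, and put
$$H(x)=\langle F(\varphi(x))\rangle .$$
This is a continuous monotone self-map of $[0,N]^n$ that sends integer points to integer points.

The first lemma is the usual least action principle (compare [5, 9]).

**Lemma 5.** *Start from $x=0$. While some $i$ has $x_i<H_i(x)$, increase one such $x_i$ by one. Every such process ends at $x^*$. Moreover, $x^*\le w$ for every real $w\in[0,N]^n$ with $H(w)\le w$.*

*Proof.* The inequalities $x\le H(x)$ and $x\le w$ hold initially. If $x_i<H_i(x)$, then integrality gives
$$x_i+1\le H_i(x)\le H_i(w)\le w_i .$$
Since $H$ is monotone, both inequalities survive the step. The process therefore ends at a solution that lies below every such $w$. ∎

Call an $n\times E$ matrix a **mixed selection** if its $i$th row is a convex combination of $0$ and the slopes of $F_i$. Call an $E\times n$ matrix a **mixed setting** if its $i$th column is a probability vector supported on $E_i$.

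**Lemma 6.** *Let $A$ be a mixed selection and $P$ a mixed setting of a non-amplifying system. Then $\det(I-\lambda AP)>0$ for $0\le\lambda<1$, and $\rho(AP)\le1$.*

*Proof.* Suppose first that $P$ is a switch setting and that each row of $A$ is a slope or zero. The spectral radius is monotone on nonnegative matrices, so $\rho(AP)\le1$. The determinant equals one at $\lambda=0$ and has no zero in $[0,1)$. Hence it is positive there.

The determinant is affine in each row of $A$ separately, and in each column of $P$ separately. Positivity therefore extends to all mixed $A$ and $P$.

By the Perron–Frobenius theorem, $\rho(AP)$ is an eigenvalue of $AP$. If it exceeded one, the determinant would vanish at $\lambda=1/\rho(AP)$. ∎

We also need a mean value formula. Let $\operatorname{clip}_C$ denote coordinatewise projection onto a box $C$. For $y,y'\in\mathbb R^E$ and $\lambda>0$, there is a mixed selection $A$ with
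$$\operatorname{clip}_C(\lambda F(y))-\operatorname{clip}_C(\lambda F(y'))=\lambda A(y-y'). \tag{2}$$
Indeed, along the segment from $y'$ to $y$, the $i$th coordinate is continuous and piecewise affine. Each piece is constant or equals $\lambda$ times a form of $F_i$. Averaging the slopes over the segment gives row $i$ of $A$.

## 3. The main algorithm

Fix a rational $\lambda\in(0,1)$, to be chosen in Section 5, and put
$$G(x)=\langle\lambda F(\varphi(x))\rangle .$$

A **grid** is a tuple $B=(B_1,\dots,B_n)$ with $\{0,N\}\subseteq B_i\subseteq\{0,\dots,N\}$. For $e\in E_i$, let $\varphi^B_e$ agree with $\varphi_e$ on $B_i$ and be affine between consecutive points of $B_i$. These functions are nondecreasing and satisfy $\sum_{e\in E_i}\varphi_e^B(t)=t$. Put
$$G^B(x)=\langle\lambda F(\varphi^B(x))\rangle .$$
Both $G$ and $G^B$ have fixed points, by Brouwer's theorem.

A **gap** of $B_i$ is an open interval $(\alpha,\beta)$ between consecutive points of $B_i$ with $\beta-\alpha\ge2$. Outside the gaps, $\varphi^B_e=\varphi_e$.

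**Lemma 7 (shared gap).** *Let $z=G(z)$ and $x=G^B(x)$. Then either $x=z$, or there is an $i$ such that $x_i$ and $z_i$ lie in the same gap of $B_i$.*

*Proof.* Suppose there is no such $i$. We claim that, for each $i$, the numbers
$$\delta_e=\varphi^B_e(x_i)-\varphi_e(z_i),\qquad e\in E_i,$$
are all nonnegative or all nonpositive.

If some $b\in B_i$ satisfies $x_i\le b\le z_i$, then for every $e\in E_i$,
$$\varphi^B_e(x_i)\le\varphi^B_e(b)=\varphi_e(b)\le\varphi_e(z_i).$$
The case $z_i\le b\le x_i$ is symmetric. In the remaining case, $x_i$ and $z_i$ lie strictly between the same two consecutive grid points. That interval is not a gap, so $\varphi_e^B=\varphi_e$ on it, and monotonicity proves the claim.

The numbers $\delta_e$, for $e\in E_i$, sum to $x_i-z_i$. By the claim, they equal $x_i-z_i$ times a probability vector. Thus
$$\varphi^B(x)-\varphi(z)=P(x-z)$$
for a mixed setting $P$. By (2), $x-z=\lambda AP(x-z)$ for a mixed selection $A$. Lemma 6 gives $x=z$. ∎

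The full grid has no gaps, so $G$ has a unique fixed point. We denote it by $z$ from now on.

**Algorithm.** Maintain weights $\omega_i(k)$ for $1\le i\le n$ and $1\le k\le N$, initially all equal to one. Write
$$S_i(k)=\sum_{l\le k}\omega_i(l),\qquad W_i=S_i(N).$$
Repeat the following round.

1. For each $i$ and each $j=1,\dots,2n$, let $k_{ij}$ be the least $k$ with $S_i(k)\ge jW_i/(2n)$. Put
$$B_i=\{0\}\cup\{k_{ij}-1,\ k_{ij}:1\le j\le 2n\}.$$
2. Compute a fixed point $x$ of $G^B$.
3. If no $x_i$ lies in a gap of $B_i$, return $x$.
4. Otherwise, for every $i$ such that $x_i$ lies in a gap $(\alpha,\beta)$ of $B_i$, double $\omega_i(k)$ for all $\alpha<k\le\beta$.

The weights are positive, so $k_{i,2n}=N$. Hence $B$ is a grid, and $|B_i|\le4n+1$.

**Proposition 8.** *The algorithm returns $z$ after at most $4n\log_2N+1$ rounds. Apart from Step 2, it runs in polynomial time.*

*Proof.* If the algorithm returns $x$, then $\varphi^B(x)=\varphi(x)$. So $x=G(x)$, and $x=z$.

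Every gap $(\alpha,\beta)$ of $B_i$ satisfies
$$S_i(\beta)-S_i(\alpha)<\frac{W_i}{2n}. \tag{3}$$
Otherwise the interval $(S_i(\alpha),S_i(\beta)]$ would contain some $jW_i/(2n)$, giving $\alpha<k_{ij}\le\beta$. Both $k_{ij}-1$ and $k_{ij}$ would then be grid points in $[\alpha,\beta]$, which forces $\beta-\alpha=1$.

For each $i$, fix $m_i\in\{1,\dots,N\}$ with $m_i-1\le z_i\le m_i$. Consider the potential
$$\Phi=\prod_{i=1}^n\frac{\omega_i(m_i)}{W_i}.$$
Initially $\Phi=N^{-n}$, and $\Phi\le1$ always.

In a round that reaches Step 4, some $x_i$ and $z_i$ share a gap $(\alpha,\beta)$. If $x\ne z$, this is Lemma 7. If $x=z$, it holds because the test in Step 3 failed. For this $i$ we have $\alpha<m_i\le\beta$, so the numerator of $\Phi$ at least doubles.

By (3), the denominator grows by a factor of at most $(1+\frac1{2n})^n\le\sqrt e$. So $\Phi$ grows by a factor of at least $2/\sqrt e>2^{1/4}$. There can be at most $4n\log_2N$ such rounds.

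After $t$ rounds, each $\omega_i$ is a step function with at most $2t+1$ steps and integer values at most $2^t$. We store only the steps. Prefix sums, quantiles and updates then take time polynomial in $n$, $t$ and $\log N$. ∎

## 4. Solving the interpolated system

**Proposition 9.** *For a grid with $|B_i|\le4n+1$, an exact fixed point of $G^B$ can be computed in time polynomial in the input length and the length of $\lambda$. In case (a) of Theorem 1, solving $4n^2+1$ linear systems suffices.*

The routers are evaluated only at grid points. We treat case (a) first, since it is all that ARRIVAL needs.

### 4.1 Case (a)

Here $F(y)=c+Ay$ with $c\ge0$. Extend each $\varphi_e^B$ to $[0,\infty)$ by keeping it constant beyond $N$. We follow a solution of
$$u=\lambda\bigl(\theta c+A\varphi^B(u)\bigr) \tag{4}$$
from $(\theta,u)=(0,0)$ to $\theta=1$.

At the current point, let $P$ be the matrix of right-hand derivatives of $\varphi^B$. It is a mixed setting with some columns possibly replaced by zero. Hence $\rho(AP)\le1$, and
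$$h=(I-\lambda AP)^{-1}\lambda c=\sum_{k\ge0}(\lambda AP)^k\lambda c\ \ge\ 0 .$$
As $s$ increases from zero, $(\theta+s,u+sh)$ satisfies (4) until some coordinate of $u$ reaches its next grid point. Move to that point, or to $\theta=1$ if this comes first, and repeat.

Coordinates never decrease, so there are at most $4n^2+1$ moves. At $\theta=1$, the vector $x=\langle u\rangle$ is a fixed point of $G^B$.

The endpoint of each move is the unique solution of the $n$ affine equations (4) valid during that move, together with one more equation. That equation is either $\theta=1$, or $u_i=b$ with $b\in B_i$ and $h_i>0$. All coefficients come directly from the input, $\lambda$ and the grid. So bit lengths are polynomial and do not accumulate.

### 4.2 Reduction to a single cell

A **cell** is a box $C=\prod_i[\alpha_i,\beta_i]$, where $\alpha_i<\beta_i$ are consecutive points of $B_i$. On $C$ we have $\varphi^B(x)=y_0+Px$ for a mixed setting $P$. Define
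$$\Gamma_C(x)=\operatorname{clip}_C\bigl(\lambda F(y_0+Px)\bigr),\qquad x\in\mathbb R^n .$$
On $C$ this equals $\operatorname{clip}_C(G^B(x))$. The map $\Gamma_C$ has a fixed point $x^C$, which is unique by (2) and Lemma 6. Moreover,
$$u\in C\ \text{ and }\ u\le G^B(u)\quad\Longrightarrow\quad u\le x^C. \tag{5}$$
This holds because $\Gamma_C$ maps the box $[u,\beta]$ into itself, and so has a fixed point there.

We maintain a cell $C$ containing some $u$ with $u\le G^B(u)$. Initially $C$ is the lowest cell and $u=0$. Compute $x=x^C$. By (5),
$$G^B(x)\ge G^B(u)\ge u\ge\alpha,$$
and therefore
$$x=\min(\beta,G^B(x))\le G^B(x). \tag{6}$$

If $x=G^B(x)$, we are done. Otherwise some $i$ has $x_i=\beta_i<G_i^B(x)\le N$. Replace the $i$th side of $C$ by the next interval of $B_i$, and take $u=x$. This preserves the invariant.

At most $4n^2$ cells are visited. It remains to compute $x^C$ for each of them.

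### 4.3 Case (b)

Consider the set
$$\{u\in C:\ u\le\lambda F(y_0+Pu)\}.$$
It is an explicitly given polytope, since each $F_i$ is a minimum of forms. Each of its points satisfies $u\le G^B(u)$, and hence $u\le x^C$ by (5). It contains $x^C$, by (6) and because $F\circ\varphi^B\ge0$. So $x^C$ is the unique maximizer of $\sum_iu_i$ over this polytope, and linear programming finds it.

### 4.4 Case (c)

Use linear programming to find a vector $w$ of polynomial length satisfying
$$w_i\ge1,\qquad w_i\ge1+\lambda\,a\cdot Pw\quad\text{for all }i\text{ and all slopes }a\text{ of }F_i. \tag{7}$$

To see that (7) is feasible, put $w^A=(I-\lambda AP)^{-1}\mathbf 1\ge\mathbf 1$ for each selection $A$. Choose $A$ to maximize the coordinate sum of $w^A$. Suppose $w^A$ violates the inequality for $i$ and $a$. Let $A'$ be $A$ with row $i$ replaced by $a$. Then $\mathbf 1-(I-\lambda A'P)w^A$ is nonnegative and nonzero. Multiplying by the nonnegative matrix $(I-\lambda A'P)^{-1}$ shows that $w^{A'}-w^A$ is nonnegative and nonzero. This contradicts the choice of $A$.

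By (2) and (7), $\Gamma_C$ is a contraction in the norm $\max_i|x_i|/w_i$, with factor $1-1/\|w\|_\infty$. In the coordinates $u_i=x_i/(Nw_i)$, it is a maximum-norm contraction of $[-1,1]^n$ into itself. Theorem A gives a point with residual at most $2^{-s}$. In these coordinates, that point is within $2^{-s}\|w\|_\infty$ of the fixed point.

Each coordinate of $x^C$ equals an endpoint of its interval, or $\lambda$ times one of the forms evaluated at $y_0+Px^C$. So $x^C$ solves a linear system with matrix $I-\lambda AP$, where the rows of $A$ are slopes or zero. This matrix is nonsingular by Lemma 6. Cramer's rule gives a computable bound of polynomial length on the denominators of $x^C$. For a suitable polynomial $s$, continued fractions therefore recover $x^C$ exactly.

This proves Proposition 9. ∎

## 5. Removing the discount

Let $K=N+\max(|c|+N\|a\|_1)$, where the maximum is over all forms of $F$. Let $q$ be the least integer with
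$$2^q>N\,(n+1)!\,(2K)^{n+1},$$
and set $\lambda=1-2^{-q}$. The integer $q$ is polynomially bounded in the input length.

**Lemma 10.** *For this $\lambda$, we have $x^*=\lceil z\rceil$.*

*Proof.* For all real $t$,
$$\lambda\langle t\rangle\le\langle\lambda t\rangle\le\langle t\rangle .$$
The second inequality gives $G\le H$. Thus $G$ maps $[0,x^*]$ into itself, and its unique fixed point satisfies $z\le x^*$. Hence $\lceil z\rceil\le x^*$. The first inequality gives
$$H(z)\le z+2^{-q}N\mathbf 1. \tag{8}$$

On the box $Q=[\lfloor z\rfloor,\lceil z\rceil]$, each $\varphi_e$ is affine, with slope $0$ or $1$ and an integer constant of absolute value at most $N$. So on $Q$, each $H_i$ is a min–max expression in finitely many affine functions, including the constants $0$ and $N$. Their coefficients are integers of absolute value at most $K$.

Let $R\subseteq Q$ be the polytope on which these functions satisfy every pairwise weak inequality that they satisfy at $z$. Then $z\in R$. On $R$, each $H_i$ coincides with a single one of these functions, say $L_i$. Consider the linear program
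$$\text{minimize } t\quad\text{subject to}\quad w\in R,\quad t\ge0,\quad L(w)\le w+t\mathbf 1 .$$
It has $n+1$ variables and integer coefficients of absolute value at most $2K$. Its optimum is attained at a vertex. By Cramer's rule, the optimum is either zero or at least
$$\frac1{(n+1)!\,(2K)^{n+1}} .$$
By (8), the optimum is at most $2^{-q}N$, which is smaller than this. So it is zero.

Thus some $w\le\lceil z\rceil$ satisfies $H(w)\le w$. Lemma 5 gives $x^*\le w\le\lceil z\rceil$. ∎

**Proof of Theorem 1.** Run the algorithm of Section 3 with this $\lambda$, using Proposition 9 for Step 2. By Proposition 8, it returns $z$ in polynomial time. By Lemma 10, rounding up gives $x^*$. In case (a), at most $(4n\log_2N+1)(4n^2+1)$ linear systems are solved. ∎

## 6. Applications

**Proof of Corollary 2.** Number the non-sink vertices $1,\dots,n$. Let $E_v$ be the set of edges leaving $v$, and let $c_v$ be the initial number of tokens at $v$. Put
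$$F_v(y)=c_v+\sum_{e\text{ enters }v}y_e .$$
Each edge has one head, so every matrix $AP$ has column sums at most one. The system is non-amplifying and falls under case (a).

A step of the process in Lemma 5 moves a token out of a vertex that holds one and has had fewer than $N$ departures. So $x^*$ is the vector of departure counts of the run with cap $N$, and $\varphi(x^*)$ gives its edge counts.

For (i) and (ii), suppose there are $m\ge1$ tokens and all periods are at most $D$. We claim that, at any stage of any run, a vertex at distance $\delta$ from the sinks has had fewer than $(2D)^\delta m$ departures.

This is clear for $\delta=0$. Let $v$ have an edge to a vertex $v'$ at distance $\delta$. At most $m$ tokens are waiting at $v'$. By induction, the number $\nu$ of arrivals at $v'$ satisfies
$$\nu+1\le(2D)^\delta m+m\le2(2D)^\delta m .$$
Also $\nu\ge\lfloor x_v/D\rfloor$. So $x_v<D(\nu+1)\le(2D)^{\delta+1}m$, which proves the claim.

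Take $N=(2D)^nm$. Then the cap never stops a vertex that can reach a sink. This proves (ii).

For (i), assume $o\ne d$. Make $d$ the only sink, and take $m=1$, $D=2$ and $N=4^n$. The two router functions at each vertex are $\lceil k/2\rceil$ and $\lfloor k/2\rfloor$. The cap can stop the train only at a vertex from which $d$ is unreachable. So the train arrives if and only if $\varphi(x^*)$ is positive on an edge entering $d$. Since $\log_2N=2n$, Theorem 1(a) uses $O(n^4)$ linear systems.

For (iii), assume $T\ge2$ and take $N=T$. Fix a vertex $v$ and an integer $0\le k\le T$, and replace $F_v$ by $\min(k,F_v)$. The new system is non-amplifying and falls under case (b). Its least solution has coordinate sum at least $T$ exactly when the walk leaves $v$ at most $k$ times in its first $T$ steps.

Binary search on $k$ therefore gives the number of departures from each vertex in those steps. The routers then give the edge counts. The token is at the unique vertex where arrivals, including the initial token, exceed departures. ∎

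**Proof of Corollary 3.** Let $m_p$ be the initial marking of place $p$. Let $x_p$ count all tokens received by $p$, including the initial ones, and let $x_t$ count the firings of $t$. The equations are
$$x_p=m_p+\sum_{t\to p}x_t,\qquad x_t=\min\Bigl(N_t,\ \min_{p\to t}\varphi_{p,t}(x_p)\Bigr).$$
Transitions, and places without outputs, are given trivial routers. Take $N=2+\max_pm_p+\sum_tN_t$, so that the global cap is inactive. By Lemma 5, every maximal firing sequence within the bounds has the counts of the least solution. These counts determine the final marking.

It remains to check that the system is non-amplifying. Each matrix $AP$ is the transposed adjacency matrix of a subgraph of the net. In this subgraph, every transition has at most one incoming arc and every place has at most one outgoing arc.

Suppose $\rho(AP)>1$. Then some strongly connected component is neither a single node nor a single circuit. It contains a circuit together with an ear, that is, a path outside the circuit with both ends on it. The first node of the ear has two outgoing arcs, so it is a transition. The last has two incoming arcs, so it is a place. The ear is a TP-handle, a contradiction.

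Theorem 1(b) now applies. ∎

## 7. The sharp comparison of ranks

This section proves Theorem 4 and is independent of the others.

Exponentiate, so that matrices have entries in $\mathbb R_{\ge0}$ and a matrix $M$ acts by $T(y)_i=\max_jM_{ij}y_j$. Its columns are *Gondran–Minoux independent* if
$$T(v^+)\ne T(v^-)\quad\text{for every real vector }v\ne0,$$
where $v^+$ and $v^-$ are the positive and negative parts of $v$. The column Gondran–Minoux rank is the largest number of independent columns. The *tropical rank* is the largest order of a square submatrix in which the maximum permutation product is positive and attained only once.

**Upper bound.** The tropical rank is invariant under transposition and does not increase on submatrices. So it suffices to rule out a matrix $M$ of tropical rank at most $r$ that has exactly $2r$ columns, all independent. Delete the zero rows of $M$.

*Step 1: the image of $T$ is a finite union of polyhedral cones of dimension at most $r$.* Cover the orthant by finitely many full-dimensional polyhedral cones such that, in the interior of each, every row $i$ attains its maximum at a single fixed column $j(i)$. On such a cone $T$ is linear, and its rank is the number $k$ of distinct columns $j(i)$.

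Choose one row for each of these columns, and scale the columns by an interior point $y$. In the resulting $k\times k$ submatrix, each diagonal entry is the strict maximum of its row. So the identity is the unique optimal permutation, and $k\le r$.

*Step 2: a polyhedron with no top homology.* Let $X$ be the set of pairs $(T(y),T(y'))$, with $y,y'\ge0$, whose coordinates sum to one. It is a compact polyhedron of dimension at most $2r-1$. The image of $T$ is closed under scaling and coordinatewise maximum. Hence, for fixed $\xi_0\in X$, normalizing $\max((1-t)\xi,\,t\xi_0)$ defines a contraction of $X$ to $\xi_0$.

Define $f:S^{2r-1}\to X$ by normalizing $(T(v^+),T(v^-))$, which is nonzero by independence. Before normalization this map is piecewise linear and positively homogeneous, so the image $Y$ of $f$ is a subpolyhedron of $X$. The exact sequence
$$0=H_{2r}(X,Y)\to H_{2r-1}(Y)\to H_{2r-1}(X)=0$$
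gives $H_{2r-1}(Y)=0$.

*Step 3: an odd map of degree zero.* The differences $u-u'$, for $(u,u')\in Y$, are nonzero by independence. By Step 1 they lie in finitely many linear subspaces of dimension at most $2r$. Choose a linear map $\pi$ into $\mathbb R^{2r}$ that is injective on each of these subspaces. Define $g:Y\to S^{2r-1}$ by normalizing $\pi(u-u')$.

The map $g\circ f$ is an odd self-map of the sphere, so it has odd degree by Borsuk's theorem. It factors through $Y$, so it has degree zero by Step 2. This is a contradiction.

**Sharpness.** Let $M$ have $2r-1$ columns, and let its rows be the indicator vectors of all $r$-subsets of the columns.

Given $v\ne0$, change its sign if necessary so that it has at least as many positive entries as negative ones. It then has at least one positive entry and at most $r-1$ negative ones. Some $r$-subset contains a positive entry and no negative entry. In that row, $T(v^+)>0=T(v^-)$. So all $2r-1$ columns are independent.

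A square $0/1$ matrix with exactly one nonzero permutation product has a row with exactly one nonzero entry. Each row of $M$ has only $r-1$ zeros, so such a submatrix of $M$ has order at most $r$. Thus the tropical rank of $M$ is at most $r$, and by the upper bound it equals $r$. ∎
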